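\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[P\'olya's conjecture]{On P\'olya's conjecture for simply connected planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
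G.~P\'olya conjectured in 1954 that the leading term of Weyl's law bounds every Dirichlet eigenvalue of a planar domain from below and every Neumann eigenvalue from above. The conjecture is known for special shapes, such as tiling domains and the disk. We prove both inequalities, for all eigenvalues, on every simply connected planar domain of finite area. The proof applies a Riemann--Roch theorem in infinite rank to one half of a harmonic sequence. We then show that the same inequalities relate the index and the energy of an arbitrary harmonic map from a disk to a sphere. This gives P\'olya's inequalities in the hyperbolic plane, an extremal property of the hemisphere for infinitely many eigenvalues, and an index bound for disks of constant mean curvature.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{P\'olya's conjecture}
Let $\Omega\subset\mathbb{R}^2$ be a domain of finite area. We denote its Dirichlet and Neumann eigenvalues, repeated according to multiplicity, by
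$$
0<\lambda_1(\Omega)\leqslant\lambda_2(\Omega)\leqslant\ldots,\qquad
0=\mu_0(\Omega)\leqslant\mu_1(\Omega)\leqslant\ldots
$$
If $\partial\Omega$ is irregular, the Neumann spectrum need not be discrete. In all cases $\mu_k(\Omega)$ stands for the min-max value of the Rayleigh quotient over $(k+1)$-dimensional subspaces of $H^1(\Omega)$.

For a bounded Lipschitz domain, Weyl's law says that $\lambda_k(\Omega)$ and $\mu_k(\Omega)$ are asymptotic to $4\pi k/\area(\Omega)$. P\'olya~\cite{P1} conjectured that for every $k\geqslant1$
\begin{equation}
\label{Polya}
\mu_k(\Omega)\area(\Omega)\leqslant 4\pi k\leqslant\lambda_k(\Omega)\area(\Omega).
\end{equation}

We summarize the earlier results known to us. P\'olya~\cite{P2} proved~\eqref{Polya} for domains that tile the plane, under an extra hypothesis in the Neumann case which Kellner~\cite{Ke} removed. The cases $k=1,2$ follow from the isoperimetric inequalities of Faber--Krahn, Krahn--Szeg\H{o} and Szeg\H{o}--Weinberger, and from~\cite{GNP,BH}. For general $k$ and $\Omega$, the estimates of Berezin~\cite{Be}, Li and Yau~\cite{LY} and Kr\"oger~\cite{Kr} miss~\eqref{Polya} by a factor of two,
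$$
\lambda_k(\Omega)\area(\Omega)\geqslant 2\pi k,\qquad \mu_k(\Omega)\area(\Omega)\leqslant 8\pi k.
$$
For convex domains Filonov~\cite{F} lowered $8\pi$ to about $6.38\pi$. Filonov, Levitin, Polterovich and Sher proved the conjecture for disks and circular sectors~\cite{FLPS1}, and its Dirichlet part for circular annuli~\cite{FLPS2}. Further families, and estimates with a small loss for large $k$, can be found in~\cite{FS,JL}. To our knowledge, the conjecture has been open even for convex domains. Our main result is the following.

\begin{theorem}
\label{Polya_th}
Let $\Omega\subset\mathbb{R}^2$ be a simply connected domain of finite area. Then for all $k\geqslant 1$
$$
\mu_k(\Omega)\area(\Omega)\leqslant 4\pi k\leqslant\lambda_k(\Omega)\area(\Omega).
$$
If $\Omega$ is bounded and has smooth boundary, both inequalities are strict.
\end{theorem}

\begin{remark}
By Laptev's theorem on products~\cite{La}, it follows that the Dirichlet P\'olya conjecture holds for $\Omega\times\Omega'\subset\mathbb{R}^{2+d}$, where $\Omega$ is as above and $\Omega'\subset\mathbb{R}^d$ is any domain of finite volume.
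\end{remark}

\subsection{Connection to harmonic maps}
On closed surfaces, eigenvalues are bounded in terms of the area by the inequalities of Yang and Yau~\cite{YY} and Korevaar~\cite{Ko}. The study of their sharpness leads to harmonic maps $\Phi\colon(M,g)\to\mathbb{S}^n$ and to a comparison of the energy with the index of a Schr\"odinger operator. These are
$$
E(\Phi)=\frac12\int_M|\nabla\Phi|_g^2\,dv_g,\qquad L_\Phi=\Delta_g-|\nabla\Phi|^2_g,
$$
where $\Delta_g$ is the non-negative Laplacian. This is how Karpukhin~\cite{K1} showed that the Yang--Yau inequality is strict in genus greater than two. It is also how the sharp bounds for all eigenvalues of $\mathbb{S}^2$ and $\mathbb{RP}^2$ were found~\cite{KNPP,K2}.

P\'olya's conjecture is a problem of the same kind. Indeed, the map $\Phi(x,y)=(\cos\sqrt\lambda x,\sin\sqrt\lambda x)$ is harmonic on $\Omega$, and it has $L_\Phi=\Delta-\lambda$ and $E(\Phi)=\frac{\lambda}{2}\area(\Omega)$. It turns out that~\eqref{Polya} has a counterpart for every harmonic map.

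Let $\ind_D(\Phi)$ and $\ind_N(\Phi)$ be the numbers of negative eigenvalues of $L_\Phi$ with Dirichlet and Neumann conditions. Let $\nul_D(\Phi)$ be the dimension of its Dirichlet kernel.

\begin{theorem}
\label{harmonic_th}
Let $(M,g)$ be a Riemannian surface diffeomorphic to the closed disk, and let $\mathbb{S}$ be the unit sphere of a separable real Hilbert space, of finite or infinite dimension. Every harmonic map $\Phi\colon M\to\mathbb{S}$ that is smooth up to the boundary satisfies
\begin{equation}
\label{harmonic_ineq}
\ind_D(\Phi)+\nul_D(\Phi)\leqslant\frac{E(\Phi)}{2\pi}\leqslant\ind_N(\Phi).
\end{equation}
\end{theorem}

\begin{remark}
No boundary condition is imposed on $\Phi$, and the bounds do not involve the dimension of $\mathbb{S}$. Both are attained. If $M$ is a hemisphere and $\Phi$ is given by the spherical harmonics of degree $l$, all three quantities in~\eqref{harmonic_ineq} equal $l(l+1)/2$.
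\end{remark}

\subsection{Applications}
The following consequences of Theorem~\ref{harmonic_th} are proved in Section~\ref{corollaries_sec}.

\begin{corollary}
\label{hyperbolic_cor}
Inequalities~\eqref{Polya} hold for every bounded simply connected domain with smooth boundary in the hyperbolic plane.
\end{corollary}

\begin{corollary}
\label{sphere_cor}
Let $k=l(l+1)/2$ with $l\geqslant1$. Among smoothly bounded topological disks $\Omega\subset\mathbb{S}^2$ of area $2\pi$, the hemisphere minimizes $\lambda_k$ and maximizes $\mu_k$. That is,
$$
\mu_k(\Omega)\leqslant l(l+1)\leqslant\lambda_k(\Omega).
$$
\end{corollary}

\begin{corollary}
\label{CMC_cor}
Let $M$ be a compact immersed disk of constant mean curvature in $\mathbb{R}^3$, with second fundamental form $II$. Then the Jacobi operator $\Delta_g-|II|^2$ has at most $\frac1{4\pi}\int_M|II|^2\,dv_g$ non-positive Dirichlet eigenvalues.
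\end{corollary}

The case $l=1$ of Corollary~\ref{sphere_cor} is classical. For minimal disks the bound in Corollary~\ref{CMC_cor} equals $\frac1{2\pi}\int_M|K|\,dv_g$. Thus the stability criterion $\int_M|K|\,dv_g<2\pi$, due to Barbosa and do Carmo~\cite{BdC}, extends to all values of the index.

\subsection{Discussion}
We do not prove P\'olya's conjecture for planar domains with holes, nor for general domains in higher dimensions. For domains with holes a new ingredient is needed, because Theorem~\ref{harmonic_th} is false on annuli. To see this, take $\Phi=(\cos y,\sin y)$ on the flat cylinder $(\mathbb{R}/L\mathbb{Z})\times[0,\pi]$, so that $E(\Phi)/2\pi=L/4$. The first inequality in~\eqref{harmonic_ineq} fails for $L<4$, and the second fails for $L=2\pi$.

Several of our tools have well-known sources. Complex-analytic methods were applied to the index of $L_\Phi$ and of minimal surfaces in~\cite{MR,EK,EM}. Harmonic sequences are due to Chern and Wolfson~\cite{CW}. Our starting point was the way~\cite[Section 4]{K1} recovers the energy by summing degrees along one half of the sequence. The connection in Section~\ref{harmonic_sec} is the compression to the Hardy space of the standard loop of flat connections of a harmonic map~\cite{U,Se}.

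Our boundary conditions are of Atiyah--Patodi--Singer type~\cite{APS}, and in rank one the count in Section~\ref{RR_sec} is that of Aharonov and Casher~\cite{AC}. Area appears as the trace of a commutator, as in the work of Helton and Howe~\cite{HH}. Finally, Dirichlet eigenvalues were related to the eigenphases of a different unitary operator, the scattering matrix, in~\cite{EP}.

\subsection{Outline of the proof}
The plane waves of frequency $\sqrt\lambda$ together form a harmonic map from $\mathbb{R}^2$ to the unit sphere of $L^2(\mathbb{S}^1)$. Its harmonic sequence $\{L_j\}_{j\in\mathbb{Z}}$ never terminates. The half $L_1\oplus L_2\oplus\ldots$ carries a connection built from the unilateral shift. This bundle has infinite rank, but its curvature has rank one, and its total flux through $\Omega$ is exactly the Weyl term $\tau=\lambda\area(\Omega)/4\pi$.

An integration by parts expresses $\int|\nabla f|^2-\lambda|f|^2$ through three squares and a boundary term, all involving an auxiliary section $u$ of this bundle. Making the negative square vanish is a Cauchy--Riemann problem, and it has at most $\tau$ obstructions. This gives the Dirichlet inequality. Making the two positive squares vanish is another Cauchy--Riemann problem, and it has at least $\tau$ independent solutions. This gives the Neumann inequality. In both problems the boundary condition is chosen so that the boundary term has the right sign. The counts then differ from $\tau$ by a sum of fractional parts of holonomy angles, and on a disk this error is always in our favour.

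\subsection*{Plan of the paper}
Section~\ref{prelim_sec} fixes notation and proves the Riemann--Roch theorem that we need. Theorem~\ref{Polya_th} is proved in Section~\ref{proof_sec}, which uses no harmonic map theory. Section~\ref{harmonic_sec} contains the proofs of Theorem~\ref{harmonic_th} and its corollaries.

\section{Preliminaries}
\label{prelim_sec}

\subsection{Schr\"odinger operators on the disk}
Let $\D$ be the unit disk with coordinate $z=x+iy$, and parametrize $\partial\D$ by $e^{it}$. Integrals over $\D$ are taken with respect to $dx\,dy$, and $\|\cdot\|$ is the corresponding $L^2$-norm. Functions are complex-valued, and Hermitian products are linear in the first argument.

For a real potential $V\in C^\infty(\cD)$ put
$$
Q_V(f)=\int_\D|df|^2-V|f|^2.
$$
Let $\ind_D(V)$ and $\nul_D(V)$ be the index and nullity of $Q_V$ on $H^1_0(\D)$, and let $\ind_N(V)$ be its index on $H^1(\D)$.

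A Riemannian surface diffeomorphic to $\cD$ is conformally diffeomorphic to it, smoothly up to the boundary, and the Dirichlet integral is conformally invariant. So it suffices to prove Theorem~\ref{harmonic_th} for $M=\cD$ with the flat metric, where it is a statement about $V=|\nabla\Phi|^2$.

\subsection{Unitary connections: background and notations}
Let $\HH$ be a separable complex Hilbert space. For $b\in\HH$ we write $b^*u=\langle u,b\rangle$. Thus $bb^*$ is an operator of rank at most one, with trace $|b|^2$.

A \emph{unitary connection} on $\cD\times\HH$ is an operator $\nabla=d+a$, where $a=A\,d\bar z-A^*dz$ and $A$ is a norm-smooth map from $\cD$ to the bounded operators on $\HH$. Its components are
$$
\nabla_{\bar z}=\partial_{\bar z}+A,\qquad\nabla_z=\partial_z-A^*,
$$
and they satisfy $\partial_{\bar z}\langle u,v\rangle=\langle\nabla_{\bar z}u,v\rangle+\langle u,\nabla_zv\rangle$. The \emph{curvature} is the self-adjoint operator
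\begin{equation}
\label{curvature}
R=[\nabla_{\bar z},\nabla_z]=-\partial_zA-\partial_{\bar z}A^*+A^*A-AA^*.
\end{equation}
Equivalently, $[\nabla_x,\nabla_y]=2iR$. The \emph{boundary form} of $\nabla$ is
$$
B(u)=\im\int_{\partial\D}\langle\nabla u,u\rangle=\im\int_0^{2\pi}\langle\nabla_tu,u\rangle\,dt.
$$
It is continuous in the $H^{1/2}$-norm of $u|_{\partial\D}$, so it is defined on $H^1(\D;\HH)$. A \emph{change of gauge} is a substitution $u=Gv$, where $G$ is a norm-smooth unitary-valued map on $\cD$. It replaces $a$ by $G^{-1}dG+G^{-1}aG$, conjugates $R$, and preserves $B$.

\begin{lemma}
\label{Weitz_lem}
For all $u\in H^1(\D;\HH)$ one has
\begin{equation}
\label{Weitz}
\|\nabla_zu\|^2-\|\nabla_{\bar z}u\|^2+\int_\D\langle Ru,u\rangle=\frac12B(u).
\end{equation}
\end{lemma}
\begin{proof}
By density we may assume that $u$ is smooth. Then $|\nabla_zu|^2-|\nabla_{\bar z}u|^2=\im\langle\nabla_yu,\nabla_xu\rangle$, while
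$$
d\im\langle\nabla u,u\rangle=\bigl(\im\langle[\nabla_x,\nabla_y]u,u\rangle+2\im\langle\nabla_yu,\nabla_xu\rangle\bigr)\,dx\wedge dy.
$$
Now apply Stokes' theorem.
\end{proof}

\begin{lemma}
\label{unique_lem}
If $u\in H^1_0(\D;\HH)$ and $\nabla_zu=0$, then $u=0$.
\end{lemma}
\begin{proof}
For $\kappa>0$ let $\nabla'$ be the connection obtained by replacing $A$ with $A+\kappa z$. Its curvature is $R-2\kappa$, and $v=e^{\kappa|z|^2}u$ satisfies $\nabla'_zv=0$. By~\eqref{Weitz},
$$
\int_\D\langle(R-2\kappa)v,v\rangle=\|\nabla'_{\bar z}v\|^2\geqslant0.
$$
For large $\kappa$ this forces $v=0$.
\end{proof}

\subsection{Riemann--Roch theorem}
\label{RR_sec}
We say that $\nabla$ has \emph{trace class curvature} if $R$ is a smooth map from $\cD$ to the Banach space of trace class operators. The \emph{flux} of such a connection is
$$
\tau=\frac1\pi\int_\D\tr R.
$$
We use the basic properties of the Fredholm determinant, see~\cite[Chapter 3]{Si}.

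\begin{lemma}
\label{gauge_lem}
Let $\nabla$ have trace class curvature and flux $\tau$. After a change of gauge, $A(z)$ is compact for all $z\in\cD$, and
$$
\nabla_t=\partial_t+i\Theta\quad\text{on }\partial\D,
$$
where $\Theta$ is a constant self-adjoint trace class operator with $\tr\Theta=\tau$.
\end{lemma}
\begin{proof}
First trivialize the bundle by parallel transport along the rays from the origin. In this gauge
$$
a=2i\Bigl(\int_0^1R(sz)\,s\,ds\Bigr)(x\,dy-y\,dx).
$$
Hence $a$ is smooth in the trace norm, and its tangential component $a_t$ on $\partial\D$ satisfies
\begin{equation}
\label{trace_a}
\int_0^{2\pi}\tr a_t\,dt=2\pi i\tau.
\end{equation}

Let $W(t)$ solve $W'=-a_tW$ with $W(0)=1$. The holonomy $W(2\pi)$ is unitary and differs from the identity by a trace class operator. It therefore has an orthonormal eigenbasis, with eigenvalues $e^{-2\pi i\theta_j}$, where $\theta_j\in\mathbb{R}$ and $\sum|\theta_j|<\infty$. Since $(\log\det W)'=-\tr a_t$, identity~\eqref{trace_a} gives $\sum\theta_j-\tau\in\mathbb{Z}$. Changing $\theta_1$ by an integer, we arrange that $\sum\theta_j=\tau$. Let $\Theta$ be the diagonal operator with entries $\theta_j$, and set
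$$
g(t)=W(t)e^{it\Theta}.
$$
Then $g(0)=g(2\pi)=1$ and $g'+a_tg=ig\Theta$. So $g$ is a smooth loop of unitary operators which transforms $\nabla_t$ into $\partial_t+i\Theta$. Moreover, $(\log\det g)'=i\tau-\tr a_t$. By~\eqref{trace_a}, the loop $\det g$ has winding number zero.

It remains to extend $g$ to the disk. Choose an orthogonal projection $\Pi$ of finite rank such that $g_\Pi=1+\Pi(g-1)\Pi$ is at distance less than $1$ from $g$ in operator norm for all $t$. The segment from $g$ to $g_\Pi$ consists of loops of invertible trace class perturbations of the identity. Hence $\det g_\Pi$ also has winding number zero. The determinant induces an isomorphism $\pi_1(GL_n(\mathbb{C}))\cong\mathbb{Z}$, so $g_\Pi$ is contractible in $GL(\Pi\HH)$.

Consequently, $g$ extends to a smooth map $G_0$ on $\cD$ with $G_0$ invertible and $G_0-1$ compact. The map $G=G_0(G_0^*G_0)^{-1/2}$ is a unitary extension with the same properties. The form $G^{-1}dG+G^{-1}aG$ has compact values, so $G$ is the required change of gauge.
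\end{proof}

We refer to the eigenvalues $\theta_j$ of $\Theta$ as the \emph{phases} of $\nabla$. They satisfy
\begin{equation}
\label{phases}
\sum_j|\theta_j|<\infty,\qquad\sum_j\theta_j=\tau.
\end{equation}

\begin{proposition}
\label{RR_prop}
Let $\nabla$ have trace class curvature and phases $\theta_j$. Let $m=(m_j)$ be a sequence of integers, only finitely many of them non-zero. There are closed subspaces $X^-_m$ and $X_m^+$ of $H^1(\D;\HH)$ with the following properties.
\begin{itemize}
\item[(a)] The operator $\nabla_{\bar z}\colon X_m^-\to L^2(\D;\HH)$ is Fredholm of index $-\sum m_j$, and
$$
B(u)\leqslant-\inf_j(1+m_j-\theta_j)\int_{\partial\D}|u|^2\,dt\qquad\text{for }u\in X_m^-.
$$
\item[(b)] The operator $\nabla_z\colon X_m^+\to L^2(\D;\HH)$ is Fredholm of index $\sum m_j$, and
$$
B(u)\geqslant\inf_j(1-m_j+\theta_j)\int_{\partial\D}|u|^2\,dt\qquad\text{for }u\in X_m^+.
$$
\end{itemize}
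\end{proposition}
\begin{proof}
We begin with scalar functions. For $v\in H^1(\D)$ let $v[n]$, $n\in\mathbb{Z}$, be the Fourier coefficients of $v|_{\partial\D}$. For $p\in\mathbb{Z}$ put
$$
Y_p^-=\{v:\ v[n]=0\text{ for }n\geqslant-p\},\qquad Y_p^+=\{v:\ v[n]=0\text{ for }n\leqslant-p\}.
$$
The operator $\partial_{\bar z}\colon H^1(\D)\to L^2(\D)$ is onto, because $\partial_{\bar z}\partial_z\colon H^2\cap H^1_0\to L^2$ is onto. Its kernel consists of the holomorphic functions in $H^1(\D)$, and $Y_0^-$ is a closed complement to this kernel. Hence $\partial_{\bar z}\colon Y_0^-\to L^2$ is an isomorphism, and $\partial_{\bar z}\colon Y_p^-\to L^2$ has index $-p$. By complex conjugation, $\partial_z\colon Y_p^+\to L^2$ has index $p$, and it is an isomorphism for $p=0$.

Now use the gauge of Lemma~\ref{gauge_lem}. Let $u_j$ be the coordinates of $u$ in an orthonormal eigenbasis of $\Theta$, and define
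$$
X_m^\pm=\{u\in H^1(\D;\HH):\ u_j\in Y^\pm_{m_j}\text{ for all }j\}.
$$
The bounds on $B$ follow from the formula
$$
B(u)=2\pi\sum_{j,n}(n+\theta_j)\,|u_j[n]|^2.
$$
The operator $\partial_{\bar z}$ on $X_m^-$ is a direct sum of scalar operators, and all but finitely many of them are copies of a single isomorphism. So it is Fredholm of index $-\sum m_j$. In the same way, $\partial_z$ on $X_m^+$ is Fredholm of index $\sum m_j$.

Finally, multiplication by a continuous compact-valued map $K$ on $\cD$ is a compact operator $H^1(\D;\HH)\to L^2(\D;\HH)$. Indeed, $K$ is a uniform limit of maps $K\Pi$, where $\Pi$ is a constant projection of finite rank, and Rellich's theorem applies to these. Thus adding $A$ or $-A^*$ preserves the Fredholm property and the index.
\end{proof}

\section{Proof of Theorem~\ref{Polya_th}}
\label{proof_sec}

We single out the structure on which the proof depends.

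\begin{definition}
\label{admissible_def}
A potential $V$ is \emph{admissible} if there exist a unitary connection $\nabla$ on some $\cD\times\HH$ and a smooth map $b\colon\cD\to\HH$ such that
\begin{equation}
\label{vortex}
\nabla_zb=0,\qquad R=bb^*,\qquad V=4|b|^2.
\end{equation}
\end{definition}

Such a connection has trace class curvature, and its flux is $\tau=\frac1{4\pi}\int_\D V$.

\begin{proposition}
\label{main_prop}
Every admissible potential satisfies
$$
\ind_D(V)+\nul_D(V)\leqslant\frac1{4\pi}\int_\D V\leqslant\ind_N(V).
$$
\end{proposition}

We first deduce inequalities~\eqref{Polya} from this proposition. The proposition itself is proved in Sections~\ref{identity_sec} and~\ref{main_sec}, and strictness in Section~\ref{strict_sec}.

\subsection{Laplace eigenvalues}
Let $e_1,e_2,\ldots$ be the standard basis of $\ell^2$, and let $Se_j=e_{j+1}$ be the unilateral shift. Then
\begin{equation}
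\label{shift}
S^*S=1,\qquad SS^*=1-e_1e_1^*,\qquad S^*e_1=0.
\end{equation}

\begin{lemma}
\label{flat_lem}
Let $h\in C^\infty(\cD)$ be holomorphic in $\D$, and let $\lambda>0$. Then $V=\lambda|h'|^2$ is admissible.
\end{lemma}
\begin{proof}
Put $c=\frac{\sqrt\lambda}{2}h'$, and take $\HH=\ell^2$, $A=\bar cS$ and $b=\bar ce_1$. Since $\partial_z\bar c=0$, formulas~\eqref{curvature} and~\eqref{shift} give
$$
R=|c|^2(S^*S-SS^*)=bb^*,\qquad\nabla_zb=-|c|^2S^*e_1=0.
$$
Also $4|b|^2=\lambda|h'|^2$.
\end{proof}

\begin{proof}[Proof of inequalities~\eqref{Polya} in Theorem~\ref{Polya_th}]
Let $h\colon\D\to\Omega$ be a Riemann map. For $0<r<1$ set
$$
h_r(z)=h(rz),\qquad\rho=|h'|^2,\qquad\rho_r=|h_r'|^2.
$$
The potentials $\lambda\rho_r$ are admissible, and $\int_\D\rho_r$ increases to $\area(\Omega)$ as $r\to1$.

\emph{Dirichlet eigenvalues.} Let $\lambda>\lambda_k(\Omega)$. There is a $k$-dimensional subspace of $C_0^\infty(\Omega)$ on which the Rayleigh quotient is less than $\lambda$. For $r$ close to $1$ all its elements are supported in $h_r(\D)$. Pulling them back by $h_r$ and applying Proposition~\ref{main_prop}, we get
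$$
k\leqslant\ind_D(\lambda\rho_r)\leqslant\frac{\lambda}{4\pi}\area(\Omega).
$$
Now let $\lambda$ decrease to $\lambda_k(\Omega)$.

\emph{Neumann eigenvalues.} If $\Omega$ is bounded with smooth boundary, then $h\in C^\infty(\cD)$. For $\lambda=\mu_k(\Omega)$, Proposition~\ref{main_prop} immediately gives
$$
k\geqslant\ind_N(\lambda\rho)\geqslant\frac\lambda{4\pi}\area(\Omega).
$$

For general $\Omega$ we argue by approximation. Suppose that there are numbers
$$
\frac{4\pi k}{\area(\Omega)}<\lambda<\lambda'<\lambda''<\mu_k(\Omega).
$$
The spectral subspace of the Neumann Laplacian for $[0,\lambda'']$ has an orthonormal basis $\phi_1,\ldots,\phi_n$ with $n\leqslant k$. Every $F\in H^1(\Omega)$ satisfies
$$
\lambda''\int_\Omega|F|^2\leqslant\int_\Omega|dF|^2+\lambda''\sum_{j=1}^n\Bigl|\int_\Omega F\bar\phi_j\Bigr|^2.
$$
Replace each $\phi_j$ by a function in $C_0^\infty(\Omega)$ that is sufficiently close to it in $L^2(\Omega)$. This changes the right-hand side by at most $(\lambda''-\lambda')\int_\Omega|F|^2$. Pulling back by $h$, we obtain $\eta_1,\ldots,\eta_n\in C_0^\infty(\D)$ such that
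\begin{equation}
\label{gap}
\lambda'\int_\D\rho|f|^2\leqslant\|df\|^2+\sum_{j=1}^n\Bigl|\int_\D f\bar\eta_j\Bigr|^2\qquad\text{for all }f\in C^\infty(\cD).
\end{equation}
By rotation invariance, the same inequality holds with $\rho(e^{it}z)$ and $\eta_j(e^{it}z)$ in place of $\rho(z)$ and $\eta_j(z)$.

Let $P_r(t)$ be the Poisson kernel, normalized to have integral $1$. Since $\rho$ is subharmonic,
$$
\rho_r(z)\leqslant\rho(rz)\leqslant\int_0^{2\pi}P_r(t)\rho(e^{it}z)\,dt.
$$
Average the rotated inequalities~\eqref{gap} against $P_r$. If $f$ is orthogonal to all $\eta_j$ in $L^2(\D)$, the result is
\begin{equation}
\label{gap_r}
\lambda'\int_\D\rho_r|f|^2\leqslant\|df\|^2+\varepsilon(r)\|f\|^2,
\end{equation}
where
$$
\varepsilon(r)=\sum_{j=1}^n\int_0^{2\pi}P_r(t)\,\|\eta_j(e^{it}\,\cdot)-\eta_j\|^2\,dt\to0\qquad\text{as }r\to1.
$$

For $r$ close to $1$, Proposition~\ref{main_prop} gives $\ind_N(\lambda\rho_r)>k$. So there is a non-zero $f\in C^\infty(\cD)$, orthogonal to all $\eta_j$, with $\|df\|^2\leqslant\lambda\int_\D\rho_r|f|^2$. For $r\geqslant\frac12$ the functions $\rho_r$ have a common positive lower bound on $\{|z|\leqslant\frac12\}$. The Poincar\'e inequality therefore yields $\|f\|^2\leqslant C\int_\D\rho_r|f|^2$, with $C$ independent of $r$. Now~\eqref{gap_r} implies $\lambda'\leqslant\lambda+C\varepsilon(r)$, which is false for $r$ close to $1$.
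\end{proof}

\subsection{An integral identity}
\label{identity_sec}
Let $\nabla$, $b$ and $V$ satisfy~\eqref{vortex}. We introduce a second unitary connection $\widehat\nabla$, on $\cD\times(\mathbb{C}\oplus\HH)$, by setting
$$
\widehat A=\begin{pmatrix}0&0\\ \sqrt2\,b&A\end{pmatrix}.
$$
By~\eqref{curvature} and~\eqref{vortex}, its curvature is
$$
\widehat R=\begin{pmatrix}2|b|^2&-\sqrt2\,(\nabla_zb)^*\\-\sqrt2\,\nabla_zb&R-2bb^*\end{pmatrix}
=\begin{pmatrix}2|b|^2&0\\0&-bb^*\end{pmatrix}.
$$
Thus $\tr\widehat R=|b|^2$, so $\widehat\nabla$ has trace class curvature and the same flux $\tau$ as $\nabla$. Let $\widehat B$ be its boundary form. We write its sections as $w=(f/\sqrt2,u)$. Then
\begin{equation}
\label{hat_nabla}
\widehat\nabla w=\Bigl(\frac{df}{\sqrt2}-\sqrt2\,b^*u\,dz,\ \nabla u+fb\,d\bar z\Bigr),
\end{equation}
and therefore
\begin{equation}
\label{hat_B}
\widehat B(w)=\frac12\im\int_{\partial\D}\bar f\,df+B(u)-2\im\int_{\partial\D}\bar f\,b^*u\,dz.
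\end{equation}

\begin{proposition}
\label{identity_prop}
For all $f\in H^1(\D)$ and $u\in H^1(\D;\HH)$, with $w=(f/\sqrt2,u)$, one has
\begin{equation}
\label{identity}
\frac14Q_V(f)+\frac12\widehat B(w)=\|\partial_zf-b^*u\|^2+\|\nabla_zu\|^2-\|\nabla_{\bar z}u+fb\|^2.
\end{equation}
\end{proposition}
\begin{proof}
We may assume that $f$ and $u$ are smooth. Expand the right-hand side and collect the terms into three groups.

The terms that involve only $f$ are handled by the equality $|df|^2=2|\partial_zf|^2+2|\partial_{\bar z}f|^2$ and by Lemma~\ref{Weitz_lem} for the trivial connection. They give
$$
\|\partial_zf\|^2-\|fb\|^2=\frac14Q_V(f)+\frac14\im\int_{\partial\D}\bar f\,df.
$$
For the terms that involve only $u$, Lemma~\ref{Weitz_lem} and $R=bb^*$ give
$$
\|b^*u\|^2+\|\nabla_zu\|^2-\|\nabla_{\bar z}u\|^2=\frac12B(u).
$$
Finally, $\nabla_zb=0$ implies $b^*\nabla_{\bar z}u=\partial_{\bar z}(b^*u)$. Hence the mixed terms equal
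\begin{align*}
-2\re\int_\D\bigl(\overline{\partial_zf}\;b^*u+\bar f\,b^*\nabla_{\bar z}u\bigr)
&=-2\re\int_\D\partial_{\bar z}(\bar f\,b^*u)\\
&=-\im\int_{\partial\D}\bar f\,b^*u\,dz.
\end{align*}
Adding the three groups and comparing with~\eqref{hat_B} proves~\eqref{identity}.
\end{proof}

\subsection{Proof of Proposition~\ref{main_prop}}
\label{main_sec}
Let $\theta_j$ and $\hat\theta_j$ be the phases of $\nabla$ and $\widehat\nabla$. We prove the more precise inequalities
\begin{align}
\ind_D(V)+\nul_D(V)&\leqslant\tau-\sum_j\bigl(\theta_j-\lfloor\theta_j\rfloor\bigr),\label{D_ineq}\\
\ind_N(V)&\geqslant\tau+\sum_j\bigl(\lceil\hat\theta_j\rceil-\hat\theta_j\bigr).\label{N_ineq}
\end{align}
Let $J$ be so large that $|\theta_j|\leqslant\frac12$ and $|\hat\theta_j|\leqslant\frac12$ for all $j>J$.

\medskip
\noindent\textbf{Dirichlet condition.} Apply Proposition~\ref{RR_prop}(a) to $\nabla$, with $m_j=\lfloor\theta_j\rfloor$ for $j\leqslant J$ and $m_j=0$ for $j>J$. Then $\inf_j(1+m_j-\theta_j)>0$. So $B(u)\leqslant0$ on $X_m^-$, with equality only if $u|_{\partial\D}=0$.

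Suppose that $f\in H^1_0(\D)$ and $u\in X_m^-$ satisfy
\begin{equation}
\label{dbar}
\nabla_{\bar z}u=-fb,\qquad Q_V(f)\leqslant0.
\end{equation}
We claim that $f=0$ and $u=0$. Since $f$ vanishes on the boundary, $\widehat B(w)=B(u)$, and~\eqref{identity} becomes
$$
\frac14Q_V(f)=\|\partial_zf-b^*u\|^2+\|\nabla_zu\|^2-\frac12B(u).
$$
Each of the three terms on the right is non-negative, so all of them vanish. In particular $u|_{\partial\D}=0$ and $\nabla_zu=0$, so $u=0$ by Lemma~\ref{unique_lem}. Then $\partial_zf=0$, and hence $f=0$. This proves the claim.

The case $f=0$ of the claim shows that $\nabla_{\bar z}$ is injective on $X_m^-$. Its range therefore has codimension $\sum m_j$ in $L^2(\D;\HH)$. Let $\mathcal F\subset H_0^1(\D)$ be the span of the eigenfunctions of $\Delta-V$ with non-positive eigenvalues. By the claim, the map $f\mapsto fb$ sends $\mathcal F$ injectively into the quotient of $L^2(\D;\HH)$ by this range. Thus
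$$
\ind_D(V)+\nul_D(V)=\dim\mathcal F\leqslant\sum_{j\leqslant J}\lfloor\theta_j\rfloor.
$$
Letting $J\to\infty$ and using~\eqref{phases}, we obtain~\eqref{D_ineq}.

\medskip
\noindent\textbf{Neumann condition.} Apply Proposition~\ref{RR_prop}(b) to $\widehat\nabla$, with $m_j=\lceil\hat\theta_j\rceil$ for $j\leqslant J$ and $m_j=0$ for $j>J$. Then $\widehat B(w)\geqslant0$ on $X_m^+$, with equality only if $w|_{\partial\D}=0$. On $X_m^+$ consider the operator
\begin{equation}
\label{operator_T}
Tw=\Bigl(\frac{\partial_zf-b^*u}{\sqrt2},\ \nabla_zu\Bigr)=\widehat\nabla_zw+\Bigl(\frac{b^*u}{\sqrt2},\ 0\Bigr),
\end{equation}
where the second equality comes from~\eqref{hat_nabla}. The last term is multiplication by a smooth family of operators of rank at most one, so it is compact from $H^1$ to $L^2$. Hence $T$ is Fredholm of index $\sum m_j$, and $\dim\ker T\geqslant\sum m_j$.

Let $w\in\ker T$ be non-zero. If $w$ vanished on $\partial\D$, Lemma~\ref{unique_lem} would give $u=0$ and then $f=0$. So $\widehat B(w)>0$, and by~\eqref{identity}
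$$
\frac14Q_V(f)=-\|\nabla_{\bar z}u+fb\|^2-\frac12\widehat B(w)<0.
$$
Thus the map $w\mapsto f$ is injective on $\ker T$, and $Q_V$ is negative definite on its image. We conclude that
$$
\ind_N(V)\geqslant\sum_{j\leqslant J}\lceil\hat\theta_j\rceil.
$$
Letting $J\to\infty$ gives~\eqref{N_ineq}. Proposition~\ref{main_prop} is proved.\qed

\subsection{Strict inequalities}
\label{strict_sec}
Let $\Omega$ be bounded with smooth boundary, and let $h\in C^\infty(\cD)$ be its Riemann map. We use the connection of Lemma~\ref{flat_lem}. By~\eqref{D_ineq} with $\lambda=\lambda_k(\Omega)$ and~\eqref{N_ineq} with $\lambda=\mu_k(\Omega)$, it is enough to show that for every $\lambda>0$ both $\nabla$ and $\widehat\nabla$ have a non-integer phase.

In the standard basis of $\ell^2$, the equations $\partial_zf=b^*u$ and $\nabla_zu=0$ read
\begin{equation}
\label{ladder}
\partial_zf=cu_1,\qquad\partial_zu_j=cu_{j+1}\quad(j\geqslant1).
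\end{equation}
As $c$ has no zeros in $\D$, a solution of~\eqref{ladder} is determined by $f$.

Suppose that all $\theta_j$ are integers, so that $\theta_j=0$ for large $j$. For large $J$ take $m_j=\theta_j-1$ for $j\leqslant J$ and $m_j=0$ otherwise. Then $B\leqslant0$ on $X_m^-$, and $\nabla_{\bar z}$ has index $J-\tau>0$ there. So it has a non-zero element $u$ in its kernel. By~\eqref{Weitz}, $\nabla_zu=0$ and $b^*u=0$. This is~\eqref{ladder} with $f=0$, so $u=0$, a contradiction.

Suppose that all $\hat\theta_j$ are integers. For large $J$ take $m_j=\hat\theta_j+1$ for $j\leqslant J$ and $m_j=0$ otherwise. Then $\widehat B\geqslant0$ on $X_m^+$, and the kernel of the operator~\eqref{operator_T} has dimension at least $\tau+J$. On this kernel the map $w\mapsto f$ is injective by~\eqref{ladder}, and $Q_V(f)\leqslant0$ by~\eqref{identity}. Since $J$ is arbitrary, this contradicts the discreteness of the Neumann spectrum. The proof of Theorem~\ref{Polya_th} is complete.\qed

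\begin{remark}
For $\Omega=\D$ one can see the phases explicitly. Let $\nu$ be a real number at which the Bessel function satisfies $J_\nu(\sqrt\lambda)=0$. The Bessel recurrence shows that
$$
u_j=(-1)^jJ_{\nu+j}(\sqrt\lambda)\,e^{-i(\nu+j)t},\qquad j\geqslant1,
$$
is parallel along $\partial\D$. So $\nu$ is congruent to a phase modulo $\mathbb{Z}$. Integer values of $\nu$ occur exactly when $\lambda$ is a Dirichlet eigenvalue of the disk.
\end{remark}

\section{Index bounds for harmonic maps}
\label{harmonic_sec}

\subsection{Proof of Theorem~\ref{harmonic_th}}
Since $\frac1{4\pi}\int_\D|\nabla\Phi|^2=E(\Phi)/2\pi$, the theorem follows from Proposition~\ref{main_prop} and the next statement.

\begin{proposition}
If $\Phi\colon\cD\to\mathbb{S}$ is a smooth harmonic map, then $V=|\nabla\Phi|^2$ is admissible.
\end{proposition}
\begin{proof}
Let $\mathcal W$ be the complexification of the Hilbert space containing $\mathbb{S}$, and put $\beta=\partial_{\bar z}\Phi$. Then $|\nabla\Phi|^2=4|\beta|^2$, and the harmonic map equation reads
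$$
\partial_z\beta=-|\beta|^2\Phi.
$$
Consider the operator $p=\beta\Phi^*$ on $\mathcal W$. It satisfies $pp^*=\beta\beta^*$ and $p^*p=|\beta|^2\Phi\Phi^*$. Since $\partial_z(\Phi^*)=\beta^*$, the harmonic map equation gives
$$
\partial_zp=pp^*-p^*p=\partial_{\bar z}p^*.
$$
Let $Z=S-1$ on $\ell^2$. By~\eqref{shift},
$$
Z+Z^*=-Z^*Z,\qquad Z^*Z-ZZ^*=e_1e_1^*,\qquad Z^*e_1=-e_1.
$$
We take
$$
\HH=\ell^2\otimes\mathcal W,\qquad A=Z\otimes p,\qquad b=e_1\otimes\beta.
$$
Then $4|b|^2=V$ and $\nabla_zb=e_1\otimes(\partial_z\beta+|\beta|^2\Phi)=0$. Finally, by~\eqref{curvature},
\begin{align*}
R&=Z^*Z\otimes(pp^*-p^*p)+Z^*Z\otimes p^*p-ZZ^*\otimes pp^*\\
&=e_1e_1^*\otimes\beta\beta^*=bb^*.\qedhere
\end{align*}
\end{proof}

\subsection{Proofs of the corollaries}
\label{corollaries_sec}
If a smooth map $\Phi$ into a Hilbert space satisfies $|\Phi|=1$ and $\Delta_g\Phi=\lambda\Phi$, then it is harmonic as a map to the unit sphere, and $|\nabla\Phi|_g^2=\lambda$. When such a map exists on a smoothly bounded topological disk $\Omega$, Theorem~\ref{harmonic_th} gives
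\begin{equation}
\label{counting}
\#\{j\geqslant1:\lambda_j(\Omega)\leqslant\lambda\}\leqslant\frac{\lambda\area(\Omega)}{4\pi}\leqslant\#\{j\geqslant0:\mu_j(\Omega)<\lambda\}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{hyperbolic_cor}]
Write the hyperbolic plane as $G/K$, with $G=SL_2(\mathbb{R})$ and $K=SO(2)$. By Bargmann's classification~\cite{Ba}, for every $\lambda>0$ there is an irreducible unitary representation $\sigma$ of $G$ with a $K$-fixed unit vector $v$ such that the smooth map $\Phi(gK)=\sigma(g)v$ satisfies $\Delta\Phi=\lambda\Phi$. It belongs to the principal series for $\lambda\geqslant\frac14$ and to the complementary series for $\lambda<\frac14$. Regarding its Hilbert space as a real one, we obtain~\eqref{counting} for all $\lambda>0$. Now take $\lambda=\lambda_k(\Omega)$ and $\lambda=\mu_k(\Omega)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{sphere_cor}]
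A suitably scaled orthonormal basis of the spherical harmonics of degree $l$ defines a map $\mathbb{S}^2\to\mathbb{S}^{2l}$. So~\eqref{counting} holds for $\lambda=l(l+1)=2k$. It gives $\lambda_k(\Omega)>l(l+1)$ if $\area(\Omega)<2\pi$, and $\mu_k(\Omega)<l(l+1)$ if $\area(\Omega)>2\pi$. The case $\area(\Omega)=2\pi$ follows because eigenvalues are continuous under smooth deformations of the boundary.

On the hemisphere, the eigenvalue $j(j+1)$ has Dirichlet multiplicity $j$ and Neumann multiplicity $j+1$. Hence $\lambda_k=\mu_k=l(l+1)$ there.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CMC_cor}]
The Gauss map $\Phi\colon M\to\mathbb{S}^2$ of a surface of constant mean curvature satisfies $\Delta_g\Phi=|II|^2\Phi$ and $|\nabla\Phi|_g^2=|II|^2$. So it is harmonic, and $L_\Phi$ is the Jacobi operator. The claim is the first inequality in~\eqref{harmonic_ineq}.
\end{proof}

\end{document}
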